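\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{The sharp curvature decay for properness of\\ embedded minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complete connected embedded minimal hypersurface of $\R^{m+1}$, $3\le m\le 5$, is proper if its second fundamental form is $O(\rho^{-(m-2)/(m-1)})$, where $\rho$ is the distance to a point. For every $m\ge3$ and every slower rate of decay, we construct a complete connected embedded minimal hypersurface that decays at that rate, lies in a half-space and is not proper. In particular, bounded curvature does not imply properness in any dimension $m\ge 3$, although it does for surfaces in $\R^3$.
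\end{abstract}

\section{Introduction}

A complete minimal submanifold of Euclidean space need not be proper. Jorge and Xavier \cite{JX} found non-flat complete minimal surfaces in a slab of $\R^3$, and Nadirashvili \cite{N} found one in a ball. One way to exclude such behaviour is to ask that the second fundamental form $\alpha$ decay. Let $\rho$ be the intrinsic distance to a fixed point. Bessa, Jorge and Montenegro \cite{BJM} proved that a complete immersed submanifold with $a(M)=\limsup_{\rho\to\infty}\rho|\alpha|<1$ is proper and has finite topology. They also proved a version for minimal submanifolds in terms of the Ricci curvature.

For embedded minimal surfaces of $\R^3$ much less is needed. Rosenberg \cite{Ro} showed that a complete embedded minimal surface of bounded curvature is proper; see also Bessa, Jorge and Oliveira-Filho \cite{BJO}. Colding and Minicozzi \cite{CM} proved properness under finite topology, Meeks and Rosenberg \cite{MR2} under positive injectivity radius, and Meeks, P\'erez and Ros \cite{MPR} under finite genus and countably many ends.

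In higher dimensions, Aryan and McWeeney \cite{AM} recently glued infinitely many catenoids into a complete embedded minimal hypersurface of $\R^{m+1}$, $m\ge3$, that is not proper. Its curvature is unbounded. In the opposite direction, Aryan, McWeeney and Tinaglia \cite{AMT} proved properness for a class of embedded minimal hypersurfaces of $\R^4$ with bounded curvature. It is then natural to ask whether Rosenberg's theorem holds for $m\geq 3$ and, if it does not, how much decay must replace boundedness.

We show that it does not hold, and we find the exact rate. For a complete hypersurface $M$ of $\R^{m+1}$ put
$$\beta=\frac{m-2}{m-1},\qquad a_\beta(M)=\limsup_{\rho\to\infty}\rho^{\beta}|\alpha|\in[0,\infty].$$
This number does not depend on the base point. By embedded we mean injectively immersed.

\begin{theorem}\label{T1}
Let $M$ be a complete connected embedded minimal hypersurface of $\R^{m+1}$, $3\le m\le5$. If $a_\beta(M)<\infty$, or more generally if $(1+|X|)^\beta|\alpha(X)|$ is bounded on $M$, then $M$ is proper.
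\end{theorem}

For $m=2$ we have $\beta=0$ and the statement is Rosenberg's theorem. Our main result says that the rate cannot be weakened at all.

\begin{theorem}\label{T2}
Let $m\ge3$ and let $\Lambda$ be any positive function with $\Lambda(t)\to\infty$ as $t\to\infty$. There is a complete connected embedded minimal hypersurface $M$ of $\R^{m+1}$ such that
\begin{itemize}
\item[(i)] $|\alpha|\le\Lambda(\rho)\,\rho^{-\beta}$ outside a compact subset of $M$;
\item[(ii)] $M$ lies in the half-space $\{x_{m+1}>0\}$ and its closure is $M\cup\{x_{m+1}=0\}$. In particular $M$ is not proper.
\end{itemize}
\end{theorem}

Taking $\Lambda(t)=\log(2+t)$ gives, in every dimension $m\ge3$, a non-proper example whose curvature is bounded and tends to zero at infinity. The examples have infinite topology, so they leave open whether the theorem of Colding and Minicozzi extends to $\R^4$. The restriction $m\le5$ in Theorem \ref{T1} comes only from the stable Bernstein theorem, and the proof works in every dimension $m\geq3$ in which that theorem holds.

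The exponent has a simple origin. At distance $d$ from a catenoidal neck of radius $r$, an end is displaced by about $r^{m-1}/d^{m-2}$. Sheets can accumulate on a hyperplane only if these displacements are small, that is, only if $r\ll d^{\beta}$. The difficulty in Theorem \ref{T2} is that large necks must join sheets that are asymptotically very close. We make room for each neck by lifting the sheet above it with still larger necks, and we place it at a saddle point of the resulting gap.

Some ingredients are borrowed. The stability of limit leaves and the description of a minimal surface near a limit plane go back to \cite{Ro,MR1}. Building minimal surfaces from balanced configurations of necks is Traizet's method \cite{Tr}; for hypersurfaces see Fakhi and Pacard \cite{FP} and Coutant \cite{Co}. The top of each of our blocks is the Costa--Hoffman--Meeks configuration of \cite{Tr}.

\section{Proof of Theorem \ref{T1}}

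Write points of $\R^{m+1}$ as $X=(x,t)$ with $x\in\R^m$, and put
$$\Phi(s)=\int_s^\infty\frac{d\sigma}{\sqrt{\sigma^{2m-2}-1}},\qquad T=\Phi(1),\qquad \Gamma(x)=\frac{|x|^{2-m}}{m-2}.$$
The graph of $r\Phi(|x|/r)$ over $|x|\geq r$ is half a catenoid of neck radius $r$. For $|x|\ge2$ we have $\Gamma(x)\le\Phi(|x|)\le C\Gamma(x)$.

The intrinsic distance dominates the Euclidean one, so in either case of the theorem $|\alpha|\le C(1+|X|)^{-\beta}$. Call \emph{limit point} the limit in $\R^{m+1}$ of a sequence that diverges in $M$. We must show that there are none.

\subsection{Limit points lie on hyperplanes}

We use the stable Bernstein theorem: a complete connected two-sided stable minimal hypersurface immersed in $\R^{m+1}$ is a hyperplane if $m=3$ \cite{CL}, $m=4$ \cite{CLMS} or $m=5$ \cite{Ma}.

Let $X_i\in M$ converge to a limit point, with $\rho(X_{i+1})\ge\rho(X_i)+i$. Since $|\alpha|$ is bounded, a subsequence of the pointed hypersurfaces $(M,X_i)$ converges to a complete minimal immersion through the limit point. Let $\iota:N\to\R^{m+1}$ be its universal cover and $\nu$ a unit normal. Over any compact connected $K\subset N$ and for large $i$, there is a normal graph $\iota+w_i\nu$ that parametrizes a piece of $M$ at bounded intrinsic distance from $X_i$, and $w_i\to0$ smoothly.

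Because $M$ is embedded, $w_{i+1}-w_i$ has no zero on $K$ for large $i$. By the Harnack inequality these differences, once normalized, subconverge to a positive Jacobi field on $N$. So $N$ is stable, and $P=\iota(N)$ is a hyperplane made of limit points.

The hyperplane $P$ is disjoint from $M$. Indeed $M\ne P$, because a hyperplane is proper. If $M$ met $P$ at a point $Y$, then by the maximum principle a small neighbourhood of $Y$ in $M$ would contain a path from one side of $P$ to the other. This path would meet the graph of $w_i$ for all large $i$. But these graphs are intrinsically far from $Y$, which contradicts embeddedness.

\subsection{$M$ is proper}

Suppose that there is a limit point. After a rigid motion it is the origin, $P=\{t=0\}$, and $M\subset\{t>0\}$. Let $h=\sup_Mt\in(0,\infty]$. By the maximum principle $M$ lies in $S=\{0<t<h\}$. A hyperplane of limit points must be horizontal and cannot separate $M$, so there is no limit point in $S$. Thus $M$ is a closed submanifold of $S$.

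Let $\lambda(x)=\eps(1+|x|)^\beta$, with $\eps>0$ small. On the intrinsic ball of radius $s=\frac12(1+|x|)^\beta$ about $(x,t)\in M$ we have $|\alpha|\le C/s$. The height is a positive harmonic function on $M$, so the gradient estimate of Cheng and Yau \cite{CY} gives $|\nabla t|\le Ct/s$ at the centre. For small $\eps$, therefore, $M$ is locally a graph of slope at most $1$ wherever $t\le\lambda(x)$.

Let $\Sigma$ be a component of $M\cap\mathcal U$, where $\mathcal U=\{0<t<\min(\lambda(x),h)\}$. The set $\mathcal U$ is diffeomorphic to $\R^{m+1}$, so $\Sigma$ separates it into two components. The upward normal of $\Sigma$ always points into the same one. Hence a vertical segment meets $\Sigma$ at most once, and $\Sigma$ is the graph of a function $u$ over a domain $\Omega$, with $|\nabla u|\le1$.

If $\Omega=\R^m$, then $u$ is affine by Moser's theorem \cite{Mo} and $M$ is a hyperplane, which is excluded. So $\partial\Omega\neq\emptyset$. Since $M$ is complete and $|\alpha|$ is bounded, the local graphs through the points of $\Sigma$ extend over balls of a fixed radius, and they stay in $S$. It follows that $u-\lambda\to0$ at every point of $\partial\Omega$. Extended by $\lambda$ outside $\Omega$, the function $u$ is $1$-Lipschitz on $\R^m$.

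Fix $y\in\partial\Omega$. Put $r=\lambda(y)/K$, with $K=4+2\Phi(2)$, and
$$\psi(x)=r\,\Phi(|x-y|/r)\qquad\text{for }|x-y|\ge2r.$$
On $\overline B(y,2r)$ we have $u\ge\lambda(y)/2\ge r\Phi(2)$. Moreover $\psi\le\lambda$. Indeed, if $|x-y|\le(1+|y|)/2$ then $\lambda(x)\ge\lambda(y)/2\geq\psi(x)$. Otherwise
$$\psi(x)\le Cr^{m-1}(1+|y|)^{2-m}\le C\eps^{m-1}\le\eps\le\lambda(x).$$
Since $u>0$ and $\psi\to0$ at infinity, the maximum principle gives $u\ge\psi$ on $\Omega\setminus B(y,2r)$. So a point $x\in\Omega$ with $|x|\le1$ satisfies either $u(x)\ge\eps/2$ or
$$u(x)\ge\frac{r^{m-1}(1+|y|)^{2-m}}{m-2}=\frac{(\eps/K)^{m-1}}{m-2}.$$
These bounds do not depend on $\Sigma$. Hence $M$ misses a neighbourhood of the origin, a contradiction. \qed

\section{Proof of Theorem \ref{T2}}

The hypersurface will consist of nearly horizontal \emph{sheets}, indexed by $j\in\mathbb Z$, joined by catenoidal \emph{necks}. A neck on \emph{level} $j$ joins the sheets $j$ and $j+1$. Three constants are chosen in this order: $R$ large, $\eta$ small, $\eps$ small. The letter $C$ and the symbol $O(\cdot)$ stand for constants that depend only on $m$, while $C_R$ may also depend on $R$.

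\subsection{The catenoid}

Let $\Cat=\{(y,t):|y|\ge1,\ |t|=T-\Phi(|y|)\}$, and let $\nu$ be the unit normal that points upward on the upper end. Fix a rotation invariant unit vector field $\xi$ along $\Cat$, with $\langle\xi,\nu\rangle>0$, that is vertical for $|y|\ge2$. For a function $\phi$ that is small in $C^1$, let $\Cat_\phi$ be the image of $X\mapsto X+\phi(X)\xi(X)$. Denote its normal by $\nu_\phi$ and its mean curvature by $\mathcal H_\phi$, and put $\mathcal M(\phi)=\mathcal H_\phi/\langle\xi,\nu_\phi\rangle$.

Let $\phi^\pm(y)$ be the restrictions of $\phi$ to the two ends $|y|\geq2$. These ends of $\Cat_\phi$ are the graphs of $\pm(T-\Phi+\phi^\pm)$, and on them
$$\mathcal M(\phi)=A\big(\nabla(\phi^\pm-\Phi)\big):\nabla^2(\phi^\pm-\Phi),\qquad A(q)=I-\frac{q\otimes q}{1+|q|^2}.$$
The linearization of $\mathcal M$ at $0$ is $L\phi=\langle\xi,\nu\rangle^{-1}J(\langle\xi,\nu\rangle\phi)$, where $J=\Delta+|\alpha|^2$.

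Let $p=2m$. For $s=1,2,4,\dots$ write $[F]_s=\big(s^{-m}\int_{s\le|y|\le2s}|F|^p\big)^{1/p}$, the integral being over $\Cat$. Define Banach spaces $\mathcal X$ and $\mathcal Y$ by the norms
$$\|\phi\|_{\mathcal X}=\sup_s s^{m-2}\big([\phi]_s+s[\nabla\phi]_s+s^2[\nabla^2\phi]_s\big),\qquad \|F\|_{\mathcal Y}=\sup_ss^m[F]_s+\int_\Cat|F|.$$
By Sobolev embedding, $|\phi|+|y||\nabla\phi|\le C\|\phi\|_{\mathcal X}|y|^{2-m}$. Since $\mathcal M$ is quasilinear, the formula on the ends gives, for small $\phi$,
\begin{equation}\label{quad}
\|\mathcal M(\phi)-L\phi\|_{\mathcal Y}\le C\|\phi\|_{\mathcal X}^2 .
\end{equation}
Fix a rotation invariant smooth function $\chi\ge0$, $\chi\not\equiv0$, supported in $|y|<2$. We identify $\R^m$ with the space of horizontal vectors.

\begin{lemma}\label{lin}
For each $F\in\mathcal Y$ there is a unique $(\phi,\mu)\in\mathcal X\times\R^m$ with
$$L\phi=F+\chi\langle\mu,\nu\rangle,\qquad\int_\Cat\chi\nu_i\phi=0\quad(1\le i\le m).$$
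It satisfies $\|\phi\|_{\mathcal X}\le C_1\|F\|_{\mathcal Y}$, with $C_1=C_1(m)$.
\end{lemma}

\pf The Sobolev inequality holds on $\Cat$ \cite{MS}, and $|\alpha|^2=O(|y|^{-2m})$. So $J$ is a symmetric Fredholm operator from the completion $\dot H^1$ of $C_c^\infty(\Cat)$ in the Dirichlet norm to its dual.

Its kernel is spanned by $\nu_1,\dots,\nu_m$ (compare \cite{FP}). To see this, separate variables. The rotation invariant Jacobi fields are spanned by $\nu_{m+1}$ and $\langle X,\nu\rangle$. One is odd, the other is even, and both have nonzero limits at the ends, so no combination decays. In the first spherical harmonics we find the $\nu_i$ and the rotations, which grow. The radial factor of $\nu_i$ is positive, so $-J$ is nonnegative on the first harmonics and positive on the higher ones.

Now $\mathcal Y\subset L^{2m/(m+2)}$. There is a unique $\mu$ that makes $\tilde F=\langle\xi,\nu\rangle(F+\chi\langle\mu,\nu\rangle)$ orthogonal to the kernel. There is then a unique solution $\psi=\langle\xi,\nu\rangle\phi\in\dot H^1$ of $J\psi=\tilde F$ with the stated normalization. Local $L^p$ estimates give $\sup|\psi|\le C\|F\|_{\mathcal Y}$, and therefore $\|\Delta\psi\|_{\mathcal Y}\le C\|F\|_{\mathcal Y}$.

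By the Sobolev inequality, the Green function of $\Cat$ is at most $C|X-X'|^{2-m}$. In Green's formula at $X=(y,t)$, use the $L^1$ bound on $\Delta\psi$ where $|X-X'|\ge|y|/4$ and the $L^p$ bound elsewhere. This gives $|\psi|\le C\|F\|_{\mathcal Y}|y|^{2-m}$. Rescaled interior estimates finish the proof. \qed

\subsection{The position of the necks}

Write $\R^m=\mathbb C\times\R\times\R^{m-3}$ and call the second factor the \emph{axis}. Let $\mathcal G$ be the group generated by the rotation of $\mathbb C$ by $2\pi/3$, complex conjugation, the reflection of the axis, and $-I$ on $\R^{m-3}$. Define
\begin{align*}
U(s,\sigma)&=\sum_{l=0}^2\Gamma\big(-s-e^{2\pi il/3},\sigma,0\big),\\
P_1(\tau,\sigma)&=6\cdot3^{-m/2}-\tau(1+\sigma^2)^{-m/2},\qquad P_2(\tau,\sigma)=-\tau\sigma(1+\sigma^2)^{-m/2},\\
P_3(\tau,\tau')&=2^{2-m}(9-3\tau+\tau^2)-\tau\tau'.
\end{align*}

The function $U$ is the potential of three equal charges. At their centre its second derivative is $-3$ in each of the $m-2$ directions normal to $\mathbb C$. By harmonicity and symmetry, its Hessian along $\mathbb C$ is a positive multiple of the identity. Hence there are $s_*\in(0,\frac12)$ and $\sigma_*\in(0,1)$ with $\partial_sU(s_*,\sigma)>0$ for $|\sigma|\le\sigma_*$. Also $\partial_sU(\frac12,\sigma)<0$, because only the charge at $1$ contributes there.

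Let $s$ range over $[s_*,\frac12]$ and $\sigma$ over $[-\sigma_*,\sigma_*]$. Say that a function \emph{points inward} in a variable if it is positive at the left endpoint of the range of that variable and negative at the right endpoint, whatever the values of the other variables. Choose compact ranges in $(0,\infty)$ for $\theta$, $\tau$ and then $\tau'$, depending only on $m$, so that
\begin{equation}\label{inward}
\begin{array}{c}
\partial_sU,\quad\partial_\sigma U,\quad U-2T\theta,\quad P_1,\quad P_2,\quad P_3\\[2pt]
\text{point inward in }s,\ \sigma,\ \theta,\ \tau,\ \sigma,\ \tau'\text{ respectively.}
\end{array}
\end{equation}

A neck $e$ has a level, a centre $p_e\in\R^m$ and a radius $r_e$. We write $c_e=r_e^{m-1}$. The necks come in \emph{stages} $k=1,2,\dots$. Stage $k$ depends on a large number $D_k$ and on parameters $\tau,\tau',\sigma_0$ and $s_i,\sigma_i,\theta_i$ $(1\le i\le4k-2)$ in the ranges above. We omit the index $k$ from the parameters. Define $d_k$ by
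\begin{equation}\label{dk}
d_k^{\,m-2}=2^kD_k^{\,m-1}.
\end{equation}
Stage $k$ consists of the following necks.
\begin{itemize}
\item \emph{Rings} $i=0,\dots,4k-2$. Ring $i$ has three necks on level $3k-2-i$, with radius $r_i$ and centres $(a_ie^{2\pi\sqrt{-1}\,l/3},t_i,0)$, $l=0,1,2$. With $c_i=r_i^{m-1}$, they are given by
\begin{gather*}
a_0=D_k,\qquad t_0=d_k+\sigma_0D_k,\qquad r_0=\eps D_k,\\
a_i=-s_ia_{i-1},\qquad t_i=t_{i-1}+\sigma_i|a_{i-1}|,\qquad r_i=\theta_i\,c_{i-1}|a_{i-1}|^{2-m}.
\end{gather*}
\item A \emph{cap} on level $3k-1$, with centre $(0,d_k,0)$ and $c_e=\tau c_0$. The rings and the cap form a \emph{block}.
\item A second block, the image of the first under the reflection of the axis.
\item A \emph{hub} on level $3k$, with centre $0$ and $c_e=\tau'c_0$.
\end{itemize}
So stage $k$ occupies the levels $-k,\dots,3k$, with at most six necks on each. Call ring $0$, the caps and the hub the \emph{leading} necks. Every level $j\ge1$ has leading necks in exactly one stage, and $\mathcal G$ permutes them transitively.

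By induction on $i$, for small $\eps$,
\begin{equation}\label{ratios}
r_i\le\eps|a_i|,\qquad r_{i+1}\le C\eps r_i .
\end{equation}
The centres of a block lie within $4D_k$ of the centre of its cap. There is a decreasing sequence $\gamma_k\in(0,1)$, depending only on $m$ and $\eps$, such that $\gamma_kD_k\le r_e\le D_k$ for every neck of stage $k$ and all values of the parameters.

Put $D_0=d_0=1$ and $N_k=(k/\eps\gamma_k)^{12}$. Choose each $D_k$ in turn so large that
\begin{gather}
\gamma_kD_k\ge N_k(1+D_{k-1}),\qquad d_k\ge N_kd_{k-1},\qquad \frac{d_k}{D_k}\ge N_k\frac{d_{k-1}}{D_{k-1}},\label{growth}\\
\Lambda(t)\ge k2^k/\gamma_k\quad\text{for all }t\ge d_k/4.\label{rate}
\end{gather}

Write $f\sim e$ if $f\ne e$ and the two necks share a sheet. Call such an $f$ \emph{distant} from $e$ if they are not in a common block. In that case $|p_e-p_f|\ge d_K/2$, where $K$ is the larger of their stages. For given $e$ and $K$ there are at most $18K$ such $f$. So if $e$ is of stage $k$ and $|x-p_e|\le D_k$, then (\ref{dk}) and (\ref{growth}) give
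\begin{equation}\label{distant}
\sum_{f\text{ distant}}c_f|x-p_f|^{2-m}\le C,\qquad\sum_{f\text{ distant}}c_f|x-p_f|^{1-m}\le\eps\gamma_k^{m-1}.
\end{equation}
Inside a block, the mutual distances between the necks of rings $i$ and $i+1$ are comparable to $|a_i|$. Hence, by (\ref{ratios}), (\ref{growth}) and the definition of $r_i$, every neck $e$ satisfies
\begin{equation}\label{sep}
\sum_{f\sim e}\Big(\frac{r_e+r_f}{|p_e-p_f|}\Big)^{1/2}\le C\eps^{1/2},\qquad\sum_{f\sim e}c_f|p_e-p_f|^{2-m}\le Cr_e .
\end{equation}
For a leading neck the second sum is at most $C\eps r_e$.

\subsection{The sheets}

To each neck attach a function $\phi_e\in\mathcal X$ with $\|\phi_e\|_{\mathcal X}\le\eta$, equivariantly under $\mathcal G$. For $|x-p_e|\ge2r_e$ put
$$v_e^\pm(x)=\pm r_e(\phi_e^\pm-\Phi)\Big(\frac{x-p_e}{r_e}\Big),\qquad W_e(x)=c_e|x-p_e|^{1-m}.$$
Then $\mp v_e^\pm$ is positive and comparable to $c_e\Gamma(x-p_e)$, and $|\nabla v_e^\pm|\le CW_e$. For $|x-p_e|\ge r_e/\eta$ we have more precisely
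\begin{equation}\label{mono}
v_e^\pm=\mp c_e\Gamma(x-p_e)(1+O(\eta)),\qquad\nabla v_e^\pm=\mp c_e\nabla\Gamma(x-p_e)+O(\eta W_e).
\end{equation}
Define
$$u_j=\sum_{e\text{ on level }j-1}v_e^++\sum_{e\text{ on level }j}v_e^-.$$
By (\ref{dk}), this series and its derivatives converge locally, uniformly in all the data.

Let $\Omega_j$ be the complement in $\R^m$ of the balls $B(p_e,Rr_e)$ of the necks on sheet $j$. These balls are disjoint by (\ref{sep}). Let $W^j$ be the sum of the $W_e$ over the same necks. If $p_e$ is the centre nearest to $x$, then $|x-p_f|\ge|p_e-p_f|/2$ for the other ones. So (\ref{sep}) gives
\begin{equation}\label{slope}
W^j(x)\le W_e(x)+C\eps^{1/2}.
\end{equation}
In particular $|\nabla u_j|\le CR^{1-m}$ on $\Omega_j$.

For $e$ on level $j$, the other necks contribute the functions $b_e^+=u_{j+1}-v_e^+$ and $b_e^-=u_j-v_e^-$ near $p_e$. Put
$$G_e=b_e^+(p_e)-b_e^-(p_e),\qquad V_e(x)=\sum_{f\sim e}\kappa_{ef}\,c_f\,\Gamma(x-p_f),$$
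where $\kappa_{ef}=-2$ if $e$ and $f$ are on the same level and $\kappa_{ef}=1$ otherwise. By (\ref{sep}) and (\ref{mono}),
\begin{equation}\label{GV}
G_e=V_e(p_e)+O(\eta r_e).
\end{equation}

Next we define heights $h_j$, with differences $H_j=h_{j+1}-h_j$. For $j\le1$ let $h_j=2^j$. For $j\ge1$ let $H_j=2Tr_e-G_e$, where $e$ is a leading neck on level $j$. By the remark after (\ref{sep}), $Tr_e\le H_j\le3Tr_e$. The \emph{gap equation} of a neck $e$ on level $j$ is
\begin{equation}\label{gap}
H_j+G_e-2Tr_e=0.
\end{equation}
It holds by definition for the leading necks.

Let $\zeta$ be a fixed smooth function of $|y|$, equal to $0$ for $|y|\le2$ and to $1$ for $|y|\ge3$. On the part $|y|\le R$ of $\Cat$, define $\hat b_e$ on the upper and lower halves by
$$\hat b_e^\pm(y)=\pm\zeta(|y|)\,\frac{b_e^\pm(p_e+r_ey)-b_e^\pm(p_e)}{r_e}.$$
Suppose that all the gap equations hold, and put
$$z_e=h_j+b_e^-(p_e)+Tr_e=h_{j+1}+b_e^+(p_e)-Tr_e.$$
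Then the piece
\begin{equation}\label{piece}
(p_e,z_e)+r_e\,\Cat_{\phi_e+\hat b_e},\qquad|y|\le R,
\end{equation}
coincides over $3\le|y|\le R$ with the graphs of $h_j+u_j$ and $h_{j+1}+u_{j+1}$. These pieces and the graphs of $h_j+u_j$ over $\Omega_j$ therefore form a connected immersed hypersurface $M$. We call the part $|y|<3$ of (\ref{piece}) the \emph{core} of $e$. Sheet $j$ is the graph of $h_j+u_j$ outside the balls $B(p_e,3r_e)$ of its necks.

We now split the minimal surface equation among the necks. Let $q_j=\nabla u_j$ on $\Omega_j$ and $q_j=0$ elsewhere. Define a function $E_e$ on $\Cat$ by
$$E_e=\begin{cases}\mathcal M(\phi_e+\hat b_e)&\text{for }|y|\le R,\\[2pt]
A\big(q_j(p_e+r_ey)\big):\nabla^2(\phi_e^\pm-\Phi)&\text{for }|y|>R,\text{ on the end attached to sheet }j.\end{cases}$$
We will solve
\begin{equation}\label{neckeq}
E_e=\chi\langle\mu_e,\nu\rangle\quad\text{for some }\mu_e\in\R^m .
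\end{equation}
The expression $A(\nabla u_j):\nabla^2u_j$ is linear in $\nabla^2u_j$. Summing (\ref{neckeq}) over the necks on sheet $j$ thus shows that $u_j$ solves the minimal surface equation on $\Omega_j$. Consequently, if (\ref{gap}) and (\ref{neckeq}) hold for all necks, the mean curvature of $M$ is supported in the cores, and it vanishes on the core of $e$ when $\mu_e=0$.

\begin{lemma}\label{self}
If $R$ is large, then $\eta$ small and then $\eps$ small, we have $\|L\phi_e-E_e\|_{\mathcal Y}\le\eta/C_1$ for every neck and all the data.
\end{lemma}

\pf By (\ref{quad}) it suffices to estimate $E_e-\mathcal M(\phi_e)$. For $f\sim e$ write $\ell_f=|p_e-p_f|$.

On $B(p_e,Rr_e)$ we have $|\nabla v_f^\pm|\le CW_f(p_e)$ and
$$r_e^{1-m/p}\|\nabla^2v_f^\pm\|_{L^p}\le C(r_e/\ell_f)^{1/2}W_f(p_e).$$
By (\ref{sep}), it follows that
\begin{equation}\label{bhat}
\|\hat b_e\|_{W^{2,p}}\le C_R\,\eps^{1/2}.
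\end{equation}
So the region $|y|\le R$ contributes at most $C_R\eps^{1/2}$.

For $|y|>R$ we have $|E_e-\mathcal M(\phi_e)|\le C\omega\,|\nabla^2(\phi_e^\pm-\Phi)|$, where $\omega=|A(q_j)-A(\nabla v_e^\pm)|$. Set $\omega=0$ for $|y|\le R$. We claim that
$$\omega\le CR^{2-2m}\qquad\text{and}\qquad\omega\le C_R\sum_{f\sim e}\min(1,W_f).$$
The first bound follows from (\ref{slope}). The second holds on $\Omega_j$ because $q_j-\nabla v_e^\pm$ is the sum of the other gradients. It holds off $\Omega_j$ because there $W_f\ge R^{1-m}$ for some $f\sim e$.

If $sr_e\le\ell_f/4$, then $[\min(1,W_f)]_s\le CW_f(p_e)$, and there are at most $C\log(\ell_f/r_e)$ such dyadic $s$. For the remaining $s$, the bound $\int_{\R^m}\min(1,W_f)^p\le Cr_f^m$ gives $[\min(1,W_f)]_s\le C(r_f/sr_e)^{1/2}$. Hence, by both parts of (\ref{sep}),
$$\sum_s[\omega]_s\le C_R\sum_{f\sim e}\Big(\frac{c_f\ell_f^{2-m}}{r_e}\cdot\frac{r_e}{\ell_f}\log\frac{\ell_f}{r_e}+\Big(\frac{r_f}{\ell_f}\Big)^{1/2}\Big)\le C_R\,\eps^{1/2}.$$
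On the other hand,
$$s^m\big[\omega\,\nabla^2(\phi_e^\pm-\Phi)\big]_s\le C[\omega]_s+CR^{2-2m}\eta,\qquad\int_{s\le|y|\le2s}\omega\,|\nabla^2(\phi_e^\pm-\Phi)|\le C[\omega]_s,$$
the latter by H\"older's inequality. Altogether
$$\|L\phi_e-E_e\|_{\mathcal Y}\le C\eta^2+CR^{2-2m}\eta+C_R\,\eps^{1/2},$$
and the lemma follows. \qed

\subsection{$M$ is minimal}

It remains to solve the gap equations and to make the vectors $\mu_e$ vanish. Given a ball $B\subset\R^m$ with outer normal $\mathbf n$ and a finite set $\mathcal J$ of sheets, define the \emph{force}
$$\mathcal F=-\frac1{|\mathbb S^{m-1}|}\sum_{j\in\mathcal J}\int_{\partial B}\Big(\sqrt{1+|\nabla u_j|^2}\;\mathbf n-\frac{\partial_{\mathbf n}u_j\,\nabla u_j}{\sqrt{1+|\nabla u_j|^2}}\Big).$$
The integral is the horizontal flux of the graph of $u_j$ through $\partial B$. In all our applications the following two conditions hold. Every neck on a sheet of $\mathcal J$ has its centre at distance at least $r_f/\eta$ from $\partial B$. Every such neck with centre in $B$ has both of its sheets in $\mathcal J$; we then write $e\in B$.

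Since $\int_{\partial B}\mathbf n=0$, the integrand may be replaced by
$$\tfrac12|\nabla u_j|^2\mathbf n-\partial_{\mathbf n}u_j\,\nabla u_j+O(|\nabla u_j|^4).$$
Let $u=\sum Q_f\Gamma(x-p_f)$. By the divergence theorem, the integral of the quadratic part for $u$ equals $|\mathbb S^{m-1}|\sum_{p_e\in B}Q_e\sum_{f\ne e}Q_f\nabla\Gamma(p_e-p_f)$. So (\ref{mono}) and (\ref{slope}) give
\begin{equation}\label{force}
\mathcal F=\sum_{e\in B}c_e\nabla V_e(p_e)+O\Big(\eta\sum_{j\in\mathcal J}\int_{\partial B}(W^j)^2\Big).
\end{equation}
In the first sum, the interactions between two necks of $B$ cancel.

We apply (\ref{force}) in three cases, all in the block of stage $k$ that contains $(0,d_k,0)$. By symmetry, the force on a neck of a ring has only two components. One is radial, pointing away from the axis, and the other is axial.

\medskip\noindent{\it A neck $e$ of ring $0$.} Let $\mathcal J$ be its two sheets and $B=B(p_e,D_k/10)$. On $\partial B$ we have $W^j\le Cc_0D_k^{1-m}$. By (\ref{ratios}) and (\ref{distant}), only the cap and the other two necks of the ring contribute to leading order. Since $\nabla\Gamma(x)=-x/|x|^m$, we get
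\begin{equation}\label{F0}
\mathcal F=c_0^2D_k^{1-m}\Big(\big(P_1(\tau,\sigma_0),P_2(\tau,\sigma_0)\big)+O(\eta)\Big).
\end{equation}

\noindent{\it A neck $e$ of ring $i\ge1$.} Let $\mathcal J$ be its two sheets, and let $B$ be the ball about $p_e$ of radius $|a_{i-1}|r_i/r_{i-1}$. This radius is at most $C\eps|a_{i-1}|$ and at least $r_i/\eps$. It is chosen so that $W_e=c_{i-1}|a_{i-1}|^{1-m}$ on $\partial B$, and hence $W^j\le CW_e$ there. By (\ref{ratios}) and (\ref{distant}), only ring $i-1$ contributes to leading order, and
\begin{equation}\label{Fi}
\mathcal F=c_ic_{i-1}|a_{i-1}|^{1-m}\Big((\partial_sU,\partial_\sigma U)(s_i,\sigma_i)+O(\eta)\Big).
\end{equation}
The level $j$ of this neck is at most $3k-3$, so $H_j\le C(1+D_{k-1})\le\eta r_i$ by (\ref{growth}). With (\ref{GV}) this gives
\begin{equation}\label{Gi}
H_j+G_e-2Tr_e=c_{i-1}|a_{i-1}|^{2-m}\big(U(s_i,\sigma_i)-2T\theta_i+O(\eta)\big).
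\end{equation}

\noindent{\it The whole block.} Let $\mathcal J=\{-k,\dots,3k\}$, and let $B$ be the ball of radius $d_k/2$ about $(0,d_k,0)$. By (\ref{growth}), on $\overline B$ the sum of the $W_f$ over the necks of other stages on these sheets is at most $\eps c_0d_k^{1-m}$. By (\ref{ratios}), the sum of the $c_f$ over the rings $i\ge1$ of stage $k$ is at most $C\eps c_0$. In particular $\sum_jW^j\le Cc_0d_k^{1-m}$ on $\partial B$.

The force is axial, and it has two leading terms. The opposite block, at distance $2d_k$, contributes $(18-6\tau+2\tau^2)c_0^2(2d_k)^{1-m}$. The hub contributes $-\tau\tau'c_0^2d_k^{1-m}$. Thus
\begin{equation}\label{FB}
\mathcal F=c_0^2d_k^{1-m}\big(P_3(\tau,\tau')+O(\eta)\big).
\end{equation}

We now assign to each parameter $w$ a function $\mathcal E_w$ of the data:
\begin{itemize}
\item to $\tau$ and $\sigma_0$, the two components of (\ref{F0});
\item to $s_i$ and $\sigma_i$, the two components of (\ref{Fi});
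\item to $\theta_i$, the left side of (\ref{Gi});
\item to $\tau'$, the force (\ref{FB}).
\end{itemize}
The errors $O(\eta)$ are uniform in $k$, in $i$ and in the data. So by (\ref{inward}), for small $\eta$ each $\mathcal E_w$ points inward in $w$.

Let $\mathcal K$ be the set of all data, that is, the parameters of all stages together with the equivariant families $(\phi_e)$ with $\|\phi_e\|_{\mathcal X}\le\eta$. Give each $\phi_e$ the $C^1_{\rm loc}$ topology and $\mathcal K$ the product topology. Then $\mathcal K$ is a compact convex metrizable subset of a locally convex space.

Define $\Psi:\mathcal K\to\mathcal K$ as follows. It sends each parameter $w$ to the point of its range nearest to $w+\mathcal E_w$. It sends $\phi_e$ to the solution given by Lemma \ref{lin} for $F=L\phi_e-E_e$. This solution has norm at most $\eta$ by Lemma \ref{self}, and equivariance is preserved by uniqueness.

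The map $\Psi$ is continuous. This is clear for the $\mathcal E_w$, which involve only $u_j$ and $\nabla u_j$. Along a convergent sequence in $\mathcal K$, second derivatives converge weakly in $L^p_{\rm loc}$, and their coefficients in $E_e$ converge boundedly almost everywhere. So $L\phi_e-E_e$ converges weakly in $L^p_{\rm loc}$ and stays bounded in $\mathcal Y$. Every subsequential limit of the solutions then solves the limit problem, and the uniqueness in Lemma \ref{lin} gives convergence.

By the Schauder--Tychonoff theorem, $\Psi$ has a fixed point. There (\ref{neckeq}) holds. Also every $\mathcal E_w$ vanishes, because it points inward. In particular all the gap equations hold and $M$ is defined.

By the first variation formula, each of the three forces is a fixed nonzero multiple of $\sum_{e\in B}Z_e$, where $Z_e$ is the horizontal part of the integral of the mean curvature vector over the core of $e$. So $Z_e=0$ for the necks of the rings. It then vanishes for the caps, by the vanishing of (\ref{FB}), and for the hubs, by symmetry. Finally,
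$$\langle Z_e,\mu_e\rangle=c_e\int_{\Cat_{\phi_e}}\chi\,\langle\xi,\nu_{\phi_e}\rangle\langle\mu_e,\nu\rangle\langle\mu_e,\nu_{\phi_e}\rangle\ge c_e(C^{-1}-C\eta)|\mu_e|^2 .$$
Hence every $\mu_e$ is zero. So $M$ is locally of class $W^{2,p}$ with zero mean curvature, and it is a smooth minimal hypersurface.

\subsection{$M$ is embedded, complete and not proper}

Extend $v_e^\pm$ from $|x-p_e|\ge3r_e$ to a function $\tilde v_e^\pm$ on $\R^m$, by giving it the value $\mp r_e\Phi(3)$ at $p_e$ and making it affine along radii. Then
\begin{equation}\label{lower}
\mp\tilde v_e^\pm(x)\ge C^{-1}c_e(|x-p_e|+r_e)^{2-m}.
\end{equation}
Let $\tilde u_j$ be $h_j$ plus the sum that defines $u_j$, with $\tilde v$ in place of $v$. Its graph is sheet $j$ with the holes filled in.

We claim that $\tilde u_{j+1}>\tilde u_j$ everywhere. Over the ball $B(p_e,Rr_e)$ of a neck on level $j$, these two functions equal $z_e\pm r_e\big(T-\Phi(\max(|y|,3))+O(\eta)\big)$, so the claim holds there. Outside these balls,
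\begin{equation}\label{order}
\tilde u_{j+1}-\tilde u_j\ge H_j+\sum_{g\text{ on level }j+1}\tilde v_g^-\;-\;C\sum_{f\text{ on level }j}c_f\Gamma(x-p_f).
\end{equation}
Consider the terms of the last sum. There are at most six leading necks $f$, and each contributes at most $CR^{2-m}r_f\le CR^{2-m}H_j$. Any other $f$ lies in a ring $i\ge1$. Pair the three necks of this ring with the three necks $g$ of ring $i-1$ of the same block, which are on level $j+1$. By (\ref{lower}):
\begin{itemize}
\item if $|x-p_f|\le|a_{i-1}|$, then $c_f\Gamma(x-p_f)\le CR^{2-m}r_f\le CR^{2-m}\tilde v_g^-(x)$;
\item if $|x-p_f|\ge|a_{i-1}|$, then $c_f\Gamma(x-p_f)\le C(c_f/c_g)\,\tilde v_g^-(x)\le C\eps\,\tilde v_g^-(x)$.
\end{itemize}
So for large $R$ and small $\eps$ the right side of (\ref{order}) is at least $H_j/2>0$. This proves the claim.

After rescaling, the core of a neck $e$ on level $j$ is $O(\eta)$-close in $C^1$ to the part $|y|<3$ of $\Cat$. So it is embedded. It lies strictly between the graphs of $\tilde u_j$ and $\tilde u_{j+1}$. Indeed, over $|y|<3$ these have radial slope $O(\eta)$ and share their boundary with the core, while over $2\le|y|\le3$ the two halves of the core have radial slopes close to $\pm|\Phi'|$. Over $|y|\le2$ the heights differ by a definite amount. Cores on the same level lie over disjoint balls. Therefore $M$ is embedded.

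The sheets $-k$ and $3k-1$ carry only necks from blocks of stages $l\ge k$. By (\ref{dk}), for these two values of $j$,
$$|\tilde u_j-h_j|\le C\sum_{l\ge k}D_l^{m-1}d_l^{2-m}\le C2^{-k}\qquad\text{on }|x|\le d_k/2.$$
Now $h_{-k}=2^{-k}$ and $h_{3k-1}\ge T\eps D_k$. So, locally uniformly, $\tilde u_j$ decreases to $0$ as $j\to-\infty$ and increases to $\infty$ as $j\to+\infty$. A finite union of sheets, together with the cores attached to them, has only compact parts over compact subsets of $\R^m$. Assertion (ii) of the theorem follows.

All the radii $r_e$ are at least $1$. So a path of finite length in $M$ crosses cores from one sheet to another only finitely many times. It stays in one of the finite unions just described, and hence in a compact subset of $M$. Thus $M$ is complete.

\subsection{$M$ has the required curvature decay}

In this subsection constants may depend on $R$, but not on $k$. Take as base point the point of sheet $1$ above the origin. To each $X=(x,t)\in M$ associate a neck $f$ as follows. If $X$ lies in a piece (\ref{piece}), take the neck of that piece. Otherwise take the neck on the sheet of $X$ whose centre is nearest to $x$. Let $k$ be the stage of $f$ and put $\ell=|x-p_f|$.

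On the pieces (\ref{piece}), interior estimates give $|\alpha|\le C/r_f$. In the other case the sheet is a graph over $B(x,\ell/2)$, with bounded slope by (\ref{slope}), so $|\alpha|\le C/\ell$. In both cases $|\alpha(X)|\le C/(r_f+\ell)$.

Every block is attached to sheet $1$. Each sheet is a graph of bounded slope over the complement of disjoint balls. We can therefore reach $f$ by going along sheet $1$ to a block of stage $k$, passing through that block, and, if $f$ is the hub, returning along sheet $3k$. This shows that $\rho(X)\le C(d_k+\ell)$. By (\ref{dk}), $d_k^\beta=2^{k/(m-1)}D_k$. Hence
\begin{equation}\label{final}
\rho^\beta|\alpha|\le C\,\frac{d_k^\beta+\ell^\beta}{r_f+\ell}\le C\,\frac{2^k}{\gamma_k}.
\end{equation}

If $k\ge2$, then also $\rho(X)\ge d_k/4$. This is clear if $X$ lies in the piece (\ref{piece}) of a neck of a block. It holds if $X$ lies in the piece of the hub, or on a sheet with no neck of an earlier stage, since every path from the base point to $X$ then passes through a block of stage at least $k$. In the remaining case the sheet of $X$ has a neck within $d_k/8$ of the origin. The nearest neck $f$ then belongs to a block of stage $k$, which forces $|x|\ge d_k/4$.

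By (\ref{rate}) and (\ref{final}), $\rho^\beta|\alpha|\le C\Lambda(\rho)/k$ at the points associated with stage $k\ge2$. On the points associated with any fixed finite set of stages, $\rho^\beta|\alpha|$ is bounded by (\ref{final}). Therefore $\rho^\beta|\alpha|/\Lambda(\rho)\to0$ as $\rho\to\infty$. This gives (i) and completes the proof of Theorem \ref{T2}. \qed

\end{document}
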